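\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=\normalfont{(\roman*)}}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{introimplant}{Theorem~\ref{thm:implant}}
\newtheorem*{introhomeo}{Theorem~\ref{thm:homeo}}
\newtheorem*{introlines}{Theorem~\ref{thm:lines}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ef}{\mathcal{E}^{\mathrm{fr}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
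\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\STop}{STop}
\DeclareMathOperator{\push}{push}

\title[Trivializing graph surgeries via a single blow-up]{Trivializing graph surgery families of 4-manifolds via a single blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Watanabe disproved the $4$-dimensional Smale conjecture using families of $4$-balls built from trivalent graphs. We show that all of these families become smoothly trivial after one blow-up, or after one connected sum with $S^2\times S^2$. In fact, they become trivial in every closed, simply connected $4$-manifold with $b_2>0$. For these manifolds, this decides an alternative left open by Lin and Xie: each of them is the fiber of a non-smoothable topological bundle over $S^3$. We also show that the space of smooth spheres isotopic to a line in $\CP^2$ does not have the homotopy type of the space of complex lines.
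\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Every smooth $4$-manifold contains a $4$-ball, so a family of diffeomorphisms of the ball which fix the boundary can be implanted in any $4$-manifold. This gives a map of classifying spaces
\[
\iota_X\colon B\Diff_\partial(D^4)\to B\Diff_\partial(X).
\]
By the Alexander trick, the families obtained in this way are topologically trivial. They are therefore natural candidates for exotic families, particularly on small manifolds such as $\CP^2$ and $S^2\times S^2$.

Watanabe~\cite{Wat,WatAdd} showed that the domain of $\iota_X$ is not contractible. To a trivalent graph $\Gamma$ with $2k$ vertices he associates a class $\beta_\Gamma\in\pi_kB\Diff_\partial(D^4)$, and he uses Kontsevich's configuration space integrals to show that many of these classes have infinite order. The first example is $\Gamma=K_4$, with $k=2$. The classes survive in $S^4$, since $\Diff(S^4)\simeq O(5)\times\Diff_\partial(D^4)$.

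\begin{question}\label{q:main}
In which closed, simply connected $4$-manifolds do the classes $\beta_\Gamma$ survive?
\end{question}

The closest earlier work is by Lin and Xie~\cite{LX}. They show that the integrals depend only on the vector bundle structure on the vertical tangent microbundle. They conclude that for every compact orientable $X$, the map $\Diff_\partial(X)\to\Homeo_\partial(X)$ is rationally either non-injective on $\pi_1$ or non-surjective on $\pi_2$. The first holds if $\beta_{K_4}$ survives rationally in $X$, and the second holds if it does not. Their argument does not determine which of these happens.

There are also some partial triviality results. Botvinnik and Watanabe~\cite{BW} show that the graph classes lift to spaces of concordances. When $k=1$, the stable isotopy theorem~\cite{Quinn,GGHKP} shows that $\beta_\Gamma$ vanishes after connected sum with an unspecified number of copies of $S^2\times S^2$.

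Our main theorem answers Question~\ref{q:main} for all manifolds other than homotopy spheres. It holds integrally and in every degree.

\begin{introimplant}
Let $X$ be a closed, simply connected, smooth $4$-manifold with $b_2(X)>0$, or the complement of an open ball in such a manifold. Then $(\iota_X)_*\beta_\Gamma=0$ for every $\Gamma$.
\end{introimplant}

This follows from Theorem~\ref{thm:main}, which allows any fundamental group and any embedding of the graph.

The proof starts from an idea of Hughes, Kim, and Miller~\cite[Section~6]{HKM}, who study single surfaces in $\CP^2$. They observe that once a surface has been summed with $\CP^1$, any tube linking the surface can be unlinked from it. In Watanabe's construction, each edge of $\Gamma$ becomes a circle linking a $2$-sphere, and the whole family is trivial if one such circle can be unlinked. We therefore sum one of the $2$-spheres with $\CP^1$. This changes the family, and the new sphere has nontrivial normal bundle, so Watanabe's surgery is not defined on it. We deal with both problems by describing the surgery through a loop of arcs. The loop factors into one that sweeps over the new sphere and one that sweeps back over $\CP^1$, and each factor gives a trivial family. Removing intersections with a dual sphere goes back to Norman~\cite{Norman}, and the factorization is modeled on leaf splitting in Habiro's clasper calculus~\cite{Habiro}.

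As a first application, we find that the second alternative of Lin and Xie holds.

\begin{introhomeo}
Let $X$ be a closed, simply connected, smooth $4$-manifold with $b_2(X)>0$. Then there is a topological $X$-bundle over $S^3$ with no fiberwise smooth structure, and $\pi_2\Diff(X)\otimes\Q\to\pi_2\Homeo(X)\otimes\Q$ is not surjective.
\end{introhomeo}

In particular, $\pi_2\Homeo(\CP^2)$ is infinite. Gauge theory has produced non-smoothable bundles for many fibers with larger second Betti number~\cite{Bar,BK,KKN}. To our knowledge, none was known with fiber $\CP^2$ or $S^2\times S^2$.

Our second application concerns the space $\LL$ of oriented smooth spheres in $\CP^2$ which are isotopic to a complex line. Let $\LL_0\subset\LL$ consist of the complex lines, and let $\A_k$ be the space of trivalent graphs recalled in Section~\ref{sec:classes}.

\begin{introlines}
For $k\ge2$, the cokernel of $\pi_k\LL_0\to\pi_k\LL$ has rank at least $\dim\A_k$. In particular, $\LL$ is not homotopy equivalent to $\LL_0$.
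\end{introlines}

\subsection*{Outline}
\begin{itemize}
\item[] {\bf Section~\ref{sec:arcs}:} We collect some facts about loops of arcs in a $4$-manifold.
\item[] {\bf Section~\ref{sec:surgery}:} We recall graph surgery and the classes $\beta_\Gamma$.
\item[] {\bf Section~\ref{sec:main}:} We show that a dual pair of spheres trivializes every graph surgery.
\item[] {\bf Section~\ref{sec:homeo}:} We construct non-smoothable bundles.
\item[] {\bf Section~\ref{sec:lines}:} We study families of spheres in $\CP^2$.
\end{itemize}

\section{Arcs and isotopies}\label{sec:arcs}

Manifolds are smooth unless stated otherwise. We write $\Diff_\partial$ for diffeomorphisms which are the identity near the boundary, and we extend these by the identity without comment. We often use the fact that homotopic arcs or circles in a $4$-manifold are isotopic.

\subsection{Framed arcs}
Let $N$ be a compact, connected, oriented $4$-manifold. Let $J\subset N$ be a neat arc with tubular neighborhood $\nu J=D^3\times I$, and write $N\setminus\nu J$ for its compact exterior. Let $\E(N)$ be the space of neat arcs which agree with $J$ near their ends, based at $J$. Let $\Ef(N)$ be the corresponding space of normally framed arcs.

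The forgetful map $\Ef(N)\to\E(N)$ is a fibration with fiber homotopy equivalent to $\Omega SO(3)$. Since $\pi_2SO(3)=0$, the group $\pi_1\Ef(N)$ is the kernel of a homomorphism $\pi_1\E(N)\to\Z/2$. We call its elements \emph{even}. The parity of a loop does not change when $N$ is enlarged.

Isotopy extension gives a homomorphism
\[
\push\colon\pi_1\Ef(N)\to\pi_0\Diff_\partial(N\setminus\nu J),
\]
which sends a loop to the monodromy of its bundle of exteriors. It is compatible with enlarging $N$. If an even loop avoids a closed set $S$ disjoint from $\nu J$, then its image has a representative supported away from $S$.

\subsection{Lassos}
A loop $\omega$ in $\E(N)$ is in particular a loop of paths, so it has a class $[\omega]\in\pi_2(N)$.

\begin{definition}\label{def:lasso}
Let $P$ be a regular neighborhood of an immersed sphere $x$ in the interior of $N\setminus\nu J$. Fix a boundary-parallel arc $\delta\subset P$, and a loop of arcs in $P$ which is based at $\delta$ and has class $[x]$. (Such a loop exists because a generic $1$-parameter family of paths consists of embeddings.) Let $p$ be an embedded path from $J$ to $\partial P$, otherwise disjoint from $J\cup P$. Push a finger of $J$ along a thin band with core $p$ until its tip is $\delta$, run the fixed loop in $P$, and pull the finger back. We call the resulting loop $\ell_p$ a \emph{lasso around $x$ along $p$}.
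\end{definition}

The class $[\ell_p]$ is the class of $x$ with whisker $p$. If $p$ and $p'$ are homotopic rel endpoints in the complement of $J\cup P$, then $\ell_p$ and $\ell_{p'}$ are homotopic. Indeed, the cores are isotopic, and so are the bands, because the normal directions to a core form a simply connected space $S^2$.

We use the following theorem of Dax; see also~\cite{Gabai,KT}.

\begin{theorem}[\cite{Dax}]\label{thm:dax}
The homomorphism $\pi_1\E(N)\to\pi_2(N)$, $\omega\mapsto[\omega]$, is surjective. Its kernel is generated by lassos around a small meridian sphere of $J$, and is trivial if $N$ is simply connected.
\end{theorem}

\begin{lemma}\label{lem:avoid}
Let $S\subset N$ be a neatly immersed compact surface disjoint from $\nu J$. If $[\omega]$ lies in the image of $\pi_2(N\setminus S)$, then $\omega$ is homotopic to a loop of arcs disjoint from $S$.
\end{lemma}

\begin{proof}
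Apply surjectivity in Theorem~\ref{thm:dax} to the exterior of $S$. This gives a loop $\omega'$ which avoids $S$ and has $[\omega']=[\omega]$ in $\pi_2(N)$. The two loops differ by lassos around a meridian sphere of $J$. Each such lasso is supported near the union of $J$ and a path, and a generic path misses $S$.
\end{proof}

\section{Graph surgery in $4$-manifolds}\label{sec:surgery}

In this section we recall Watanabe's construction~\cite{Wat,WatAdd}. Let $X$ be a compact, connected, oriented $4$-manifold. All bundles with fiber $X$ are trivialized near $\partial X$, and isomorphisms respect this trivialization.

\subsection{Leaves and vertices}
By a \emph{graph} we mean a finite, connected, trivalent graph $\Gamma$ without self-loops, whose edges are directed so that no vertex is a source or a sink. A vertex has \emph{type I} if it has two outgoing edges, and \emph{type II} if it has two incoming edges. If $\Gamma$ has $2k$ vertices, then there are $k$ of each type.

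Embed $\Gamma$ in the interior of $X$, and choose disjoint small balls around the midpoints of the edges. In the ball of an edge $e\colon u\to u'$, cut the edge and insert a Hopf link consisting of a circle $a_e$ and a $2$-sphere $b_e$. Join $a_e$ to the half-edge at $u$, and $b_e$ to the half-edge at $u'$. Inside this ball, $a_e$ bounds a standard disk $D_e$ meeting $b_e$ once, and $b_e$ bounds a standard $3$-ball meeting $a_e$ once.

Each vertex $u$ is now joined by three \emph{stems} to three \emph{leaves}. Let $V_u$ be a thin regular neighborhood of the union of these stems and leaves. The thickened standard disk of a circle leaf gives a $2$-handle attached to $V_u$, and the thickened standard ball of a sphere leaf gives a $3$-handle. We call these the \emph{standard handles}. Together with its three standard handles, $V_u$ forms a $4$-ball. The cocores of the handles form a trivial framed string link in this ball, with exterior $V_u$. Its components are two disks and an arc for type I, and a disk and two arcs for type II.

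\begin{definition}
A \emph{surgery datum} at $u$ is an element of $\pi_j$ of the space of such framed string links, where $j=0$ for type I and $j=1$ for type II. We require it to be \emph{Brunnian}, meaning that it becomes trivial when any one component is forgotten. \emph{Surgery at $u$} replaces $V_u$ by the exterior of this string link (type I), or by the bundle of exteriors over $S^1$ (type II).
\end{definition}

Watanabe's data are a Borromean string link and a Borromean loop of string links. We will use only that they are Brunnian.

\begin{notation}
For a set $U$ of vertices, $E_U$ denotes the bundle obtained from $X$ by surgery at every vertex of $U$. Its base is a torus with one factor for each type II vertex in $U$, and we pull it back to larger tori without changing notation. When $U$ contains all vertices, we write $E_\Gamma\to T^k$.
\end{notation}

\begin{lemma}\label{lem:normal}
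Choose a sphere leaf of $u$. Let $W$ be the union of $V_u$ with the standard $3$-handle of this leaf, and let $J$ be the cocore of that handle. Then the surgery datum at $u$ comes from an element of $\pi_j\Ef(W)$ which becomes trivial when either remaining standard handle is attached to $W$.
\end{lemma}

\begin{proof}
Forgetting the component $J$ is a fibration with fiber $\Ef(W)$, so a Brunnian datum comes from this fiber. Now forget one of the other components. On the resulting space of $2$-component string links, the fibration which forgets $J$ has a section up to homotopy: shrink the remaining component away from the standard arc $J$. Hence the inclusion of its fiber has trivial kernel on $\pi_j$, and the last claim follows from the Brunnian property.
\end{proof}

\begin{remark}\label{rem:class}
Suppose that $u$ has type II, and let $\omega\in\pi_1\Ef(W)$ be given by Lemma~\ref{lem:normal}. Then $W\simeq S^1\vee S^2$, so $\pi_2(W)=\Z[t^{\pm1}]\cdot b$, where $t$ is the circle leaf and $b$ is the remaining sphere leaf. Since $\omega$ becomes trivial when the standard $2$-handle is attached, we have
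\[
[\omega]=f(t)\,b\qquad\text{with}\qquad f(1)=0.
\]
\end{remark}

\begin{lemma}\label{lem:proper}
If $U$ is a proper subset of the vertices, then $E_U$ is a trivial $X$-bundle.
\end{lemma}

\begin{proof}
Suppose that $U$ is nonempty. As $\Gamma$ is connected, some edge joins a vertex $u\in U$ to a vertex outside $U$. The standard handle $h$ of the corresponding leaf of $u$ misses $V_{u'}$ for all other $u'\in U$. By the Brunnian property, surgery at $u$ is trivial on $V_u\cup h$ rel boundary. Thus $E_U\cong E_{U\setminus\{u\}}$, and we conclude by induction.
\end{proof}

The fiber of $E_\Gamma$ over the basepoint involves only the type I vertices. Therefore $E_\Gamma$ is an $X$-bundle.

\subsection{The classes $\beta_\Gamma$}\label{sec:classes}
Let $F$ be the $(k-1)$-skeleton of $T^k$, and let $c\colon T^k\to T^k/F=S^k$ be the collapse map.

\begin{lemma}\label{lem:sphere}\
\begin{enumerate}
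\item Let $Y$ be a connected space and $\beta\in\pi_k(Y)$. If $\beta\circ c$ is null-homotopic, then $\beta$ is trivial.
\item When $X=D^4$, there is a unique $\beta_\Gamma\in\pi_kB\Diff_\partial(D^4)$ such that $\beta_\Gamma\circ c$ classifies $E_\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both claims are clear for $k=1$. In general, $\Sigma T^k$ splits as a wedge of spheres, one for each coordinate subtorus of positive dimension. In particular, the attaching map of the top cell of $T^k$ has null-homotopic suspension. The first map in the exact sequence of pointed sets $[\Sigma F,Y]\to\pi_k(Y)\to[T^k,Y]$ is therefore trivial. Since a based map which is freely null-homotopic is null-homotopic as a based map, this proves (i).

Stacking of cubes makes $B\Diff_\partial(D^4)$ a loop space. By Lemma~\ref{lem:proper}, the classifying map of $E_\Gamma$ is null-homotopic on every proper coordinate subtorus. The splitting of $\Sigma F$ shows that it is null-homotopic on $F$, so it factors through $c$. Here $c^*$ is a homomorphism, so uniqueness follows from (i).
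\end{proof}

Watanabe's parameter space has further components, over which some of the type I surgeries are omitted. These carry trivial bundles by Lemma~\ref{lem:proper}.

Let $\A_k$ be the rational vector space of trivalent graphs with $2k$ vertices, modulo the IHX relation and the sign relations for even dimensions, as in~\cite{Wat}. The space $\A_2$ is $1$-dimensional and is spanned by $K_4$.

\begin{theorem}[\cite{Wat,WatAdd}]\label{thm:watanabe}
For the Borromean surgery data and $k\ge2$, the classes $\beta_\Gamma$ generate a subgroup of $\pi_kB\Diff_\partial(D^4)$ of rank at least $\dim\A_k$. The class $\beta_{K_4}$ has infinite order.
\end{theorem}

\section{Trivializing graph surgeries}\label{sec:main}

\subsection{Overview}

\begin{definition}
A \emph{dual pair} in $X$ is a pair of generically immersed $2$-spheres $A,A'$ in the interior of $X$ which meet each other transversely in exactly one point.
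\end{definition}

There is no condition on self-intersections or normal bundles. Two lines in $\CP^2$ form a dual pair, as do the two factors of $S^2\times S^2$.

\begin{theorem}\label{thm:main}
Let $X$ be a compact, connected, oriented $4$-manifold containing a dual pair. Then for every graph $\Gamma\subset X$ and all surgery data, the bundle $E_\Gamma\to T^k$ is trivial.
\end{theorem}

The proof has three steps.
\begin{enumerate}[1.]
\item We show that a vertex can be erased if one of its circle leaves is null-homotopic away from everything else. (Section~\ref{sec:erase})
\item We choose a type II vertex $w$ on a directed cycle, and use the dual pair to factor its monodromy. Each factor misses a null-homotopy of the preceding circle leaf. (Section~\ref{sec:factor})
\item For each factor, we erase the other vertices of the cycle in reverse order. The factor then becomes isotopic to the identity. (Section~\ref{sec:proof})
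\end{enumerate}

\subsection{Erasing a vertex}\label{sec:erase}

\begin{lemma}\label{lem:erase}
Let $a$ be a circle leaf of a vertex $v$, and let $C\supset\partial X$ be a closed set disjoint from $V_v$. Suppose that $a$ is null-homotopic in the complement of $C$ and the other two leaves of $v$. Then $E_{\{v\}}$ is isomorphic to the product bundle, by an isomorphism which is the identity near $C$.
\end{lemma}

\begin{proof}
In the stated complement, $a$ is isotopic to a small circle, so it bounds an embedded disk. We may take this disk to agree with the standard disk near $a$, since the normal directions to $a$ form a $2$-sphere. By general position, its interior misses the stems. After shrinking $V_v$, the disk gives a $2$-handle $h'\subset X\setminus C$ attached to $V_v$. It has the same attaching region as the standard handle of $a$, but possibly a different framing.

Take $W$ and $J$ as in Lemma~\ref{lem:normal}, and form the abstract union $W'=W\cup h'$. The exterior of $J$ in $W'$ is $V_v\cup h'$. It is therefore enough to show that the surgery datum becomes trivial in $\pi_j\Ef(W')$.

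{\bf Case 1: $v$ has type II.} Then $W'$ is simply connected. By Remark~\ref{rem:class}, the loop has class $f(1)b=0$ in $\pi_2(W')$. It is trivial in $\pi_1\E(W')$ by Theorem~\ref{thm:dax}, and hence in $\pi_1\Ef(W')$.

{\bf Case 2: $v$ has type I.} Framed arcs in a $4$-manifold are isotopic if the corresponding paths in the oriented frame bundle are homotopic rel endpoints. Let $G$ be the fundamental group of the oriented frame bundle of $W$. It is a central extension of $\pi_1(W)=\langle a,a'\rangle$ by $\{1,z\}\cong\Z/2$, where $a'$ is the other circle leaf. The surgery datum differs from $J$ by an element $g\in G$.

Attaching a $2$-handle along $a$ kills one of the two lifts of $a$ to $G$. Say the standard handle kills $\tilde a$. By Lemma~\ref{lem:normal}, $g$ is a product of conjugates of $\tilde a^{\pm1}$. Since $g$ also dies when the standard handle of $a'$ is attached, the exponents in this product sum to zero. The product is thus unchanged if each $\tilde a$ is replaced by $z\tilde a$. Hence $g$ dies in the frame bundle of $W'$, whichever lift $h'$ kills.
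\end{proof}

\subsection{Factoring the monodromy of a vertex}\label{sec:factor}

\begin{lemma}\label{lem:cycle}
Some type II vertex of $\Gamma$ lies on a directed cycle.
\end{lemma}

\begin{proof}
Choose a strongly connected component of $\Gamma$ which no edge leaves. The total out-degree of its vertices is at most their total in-degree, so it contains a type II vertex $w$. The outgoing edge of $w$ ends in the same component, so there is a directed path back to $w$.
\end{proof}

\begin{notation}
Fix a type II vertex $w$ and a directed cycle
\[
w\xrightarrow{e_0}v_1\xrightarrow{e_1}v_2\to\cdots\to v_r\xrightarrow{e_r}w,
\]
where $r\ge1$ and $w,v_1,\ldots,v_r$ are distinct. Let $Z$ be obtained from $X$ by deleting the interiors of all $V_u$ with $u\ne w$. Let $\phi\in\Diff_\partial(Z)$ be the monodromy of the surgery at $w$. It is supported in $V_w$.
\end{notation}

\begin{proposition}\label{prop:factor}
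Suppose that $X$ contains a dual pair. Then $\phi$ is isotopic in $\Diff_\partial(Z)$ to a product $\phi_1\phi_2$, and $a_{e_r}$ bounds immersed disks $\Delta_1,\Delta_2$ in the interior of $X$, so that the following hold for $i=1,2$.
\begin{enumerate}
\item The disk $\Delta_i$ misses the other two leaves of $v_r$, and misses $V_u$ for all $u\ne v_r,w$.
\item The support of $\phi_i$ misses $\Delta_i$ and $D_{e_1},\ldots,D_{e_{r-1}}$.
\item The map $\phi_i$ is isotopic to the identity in $\Diff_\partial(Z\cup V_{v_1})$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1: Writing $\phi$ as a push.}
Let $e'\colon u'\to w$ be the incoming edge of $w$ other than $e_r$. It is not an edge of the cycle. Apply Lemma~\ref{lem:normal} to the leaf $b_{e'}$ of $w$, obtaining $W\subset X$, an arc $J$, and a loop $\omega\in\pi_1\Ef(W)$.

The circle $a_{e'}$ crosses the standard $3$-handle of $b_{e'}$ along its cocore. We may thus take $J$ to be a subarc of $a_{e'}$, with thin tubular neighborhood $\nu J=W\cap V_{u'}$. Set $N=Z\cup\nu J$. Then $W\subset N$, the exterior of $J$ in $N$ is $Z$, and $\phi=\push(\omega)$. By Remark~\ref{rem:class},
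\[
[\omega]=f(t)\,b,\qquad f(t)=\sum_j n_j(t^j-1),
\]
for some integers $n_j$, where $t$ is the class of $a_{e_0}$ and $b$ is the class of $b_{e_r}$.

Let $N^+$ be the union of $N$ with a thin neighborhood of $D_{e_0}$. The exterior of $J$ in $N^+$ lies in $Z\cup V_{v_1}$. By Lemma~\ref{lem:normal}, $\omega$ is trivial in $\pi_1\Ef(N^+)$.

{\bf Step 2: Separating $b_{e_r}$ from $D_{e_r}$.}
Let $A,A'$ be a dual pair. The sets $V_u$ and their standard handles all lie in a regular neighborhood of $\Gamma$, so after an ambient isotopy we may assume that $A\cup A'$ misses them. Choose an arc in the interior of $Z$ from the point $b_{e_r}\cap D_{e_r}$ to the point $A\cap A'$. We take its interior to miss $A\cup A'$, all leaves, and all disks $D_e$.

A small neighborhood of this arc is a $4$-ball. The surfaces $b_{e_r}\cup D_{e_r}$ and $A\cup A'$ meet its boundary in a split union of two Hopf links. Identify the ball with $D^3\times I$ so that these links are $H\times\{0\}$ and $H\times\{1\}$, with the component on $b_{e_r}$ matched to the component on $A$. Replace the four disks inside the ball by the two annuli $H\times I$. We obtain an immersed sphere and an immersed disk
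\[
x=b_{e_r}\#A,\qquad\Delta_1=D_{e_r}\#A',
\]
which are disjoint from each other. Let $\Delta_2=D_{e_r}$. Both disks satisfy (i).

{\bf Step 3: The first factor.}
Let $P\subset Z$ be a regular neighborhood of $x$, thin enough to miss $\Delta_1$ and $D_{e_0},\ldots,D_{e_{r-1}}$. Let $p$ be a path in $W$ from $J$ to $\partial P$ which follows the whisker of $b$. With this whisker, $x$ has class $b+\alpha\in\pi_2(N)$, where $\alpha$ is the class of $A$ with some whisker and orientation.

Let $p_j$ be a path which runs $j$ times around $a_{e_0}$ and then follows $p$. We may take $p$ and each $p_j$ to be embedded, to meet $J\cup P$ only at their ends, and to miss $\Delta_1,D_{e_1},\ldots,D_{e_{r-1}}$. Using lassos around $x$, all with the same loop inside $P$, define
\[
\omega_1=\prod_j\bigl(\ell_{p_j}\ell_p^{-1}\bigr)^{n_j}\in\pi_1\E(N).
\]
Then $[\omega_1]=f(t)(b+\alpha)$, and $\omega_1$ avoids $\Delta_1,D_{e_1},\ldots,D_{e_{r-1}}$.

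The disk $D_{e_0}$ lies in $N^+$ and misses $J\cup P$. Hence each $p_j$ is homotopic to $p$ in the complement of $J\cup P$ in $N^+$, and $\omega_1$ is trivial in $\pi_1\E(N^+)$. In particular, $\omega_1$ is even, even though the individual lassos need not be. Let $\phi_1=\push(\omega_1)$. It has a representative satisfying (ii) and (iii).

{\bf Step 4: The second factor.}
Let $\omega_2=\omega_1^{-1}\omega$. This loop is even and is trivial in $N^+$, since the same is true of $\omega$ and $\omega_1$. Its class is
\[
[\omega_2]=-f(t)\,\alpha,
\]
which is a sum of whiskered copies of $A$. The sphere $A$ misses $S=N\cap(D_{e_1}\cup\cdots\cup D_{e_r})$, and so do generic whiskers. The tube $\nu J$ misses $S$ because $e'$ is not on the cycle. By Lemma~\ref{lem:avoid}, we may assume that $\omega_2$ avoids $S$. Then $\phi_2=\push(\omega_2)$ has a representative satisfying (ii) and (iii), and $\phi$ is isotopic to $\phi_1\phi_2$.
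\end{proof}

\begin{remark}
When $A$ and $A'$ are lines in a $\CP^2$ summand, Step 2 sums the leaf $b_{e_r}$ with $\CP^1$, after which its meridian bounds a disk in its complement. This is the mechanism which unlinks tubes in~\cite[Section~6.1]{HKM}.
\end{remark}

\subsection{Trivializing the bundle}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $U$ be the set of all vertices other than $w$. The bundle $E_U\to T^{k-1}$ contains the product $Z\times T^{k-1}$. Each $\psi\in\Diff_\partial(Z)$ therefore extends to a bundle automorphism $\hat\psi$ of $E_U$, and $E_\Gamma$ is the fiberwise mapping torus of $\hat\phi$. We claim that $\hat\phi$ is isotopic to the identity through bundle automorphisms. By Proposition~\ref{prop:factor}, it suffices to prove this for $\hat\phi_1$ and $\hat\phi_2$ separately.

Fix $i\in\{1,2\}$. Let $C$ be the union of $\partial X$, the support of $\phi_i$, and the sets $V_u$ for $u\in U\setminus\{v_r\}$. By parts (i) and (ii) of Proposition~\ref{prop:factor}, the disk $\Delta_i$ allows us to apply Lemma~\ref{lem:erase} to $v_r$. We obtain an isomorphism $E_U\cong E_{U\setminus\{v_r\}}$ which is the identity near the support of $\phi_i$. It thus carries the automorphism $\hat\phi_i$ of the first bundle to the automorphism $\hat\phi_i$ of the second.

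Suppose that $v_r,\ldots,v_{m+1}$ have been erased in this way, with $m\ge1$. The disk $D_{e_m}$ misses the support of $\phi_i$, and it meets $V_u$ only for $u=v_m$ and $u=v_{m+1}$. There is no longer a surgery at $v_{m+1}$, so Lemma~\ref{lem:erase} erases $v_m$ as well.

Hence $\hat\phi_i$ is conjugate to the automorphism which $\phi_i$ induces on $E_{U\setminus\{v_1,\ldots,v_r\}}$. This bundle contains the product $(Z\cup V_{v_1})\times T^{k-1}$. By part (iii) of Proposition~\ref{prop:factor}, the automorphism is isotopic to the identity. This proves the claim.

We conclude that $E_\Gamma\cong E_U\times S^1$, which is trivial by Lemma~\ref{lem:proper}.
\end{proof}

\begin{theorem}\label{thm:implant}
Let $X$ be a closed, simply connected, smooth $4$-manifold with $b_2(X)>0$, or the complement of an open ball in such a manifold. Then $(\iota_X)_*\beta_\Gamma=0$ for every $\Gamma$.
\end{theorem}

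\begin{proof}
The intersection form of $X$ is nonzero and unimodular, and $\pi_2(X)=H_2(X)$. So there are two immersed spheres with algebraic intersection number $1$. In a simply connected $4$-manifold, such spheres are regularly homotopic to spheres which meet each other exactly once, at the cost of new self-intersections. (This is the geometric Casson lemma; see~\cite[Chapter~1]{FQ}.) Thus $X$ contains a dual pair.

Embed $\Gamma$ in $D^4\subset X$. The bundle $E_\Gamma$ is classified by $\iota_X\circ\beta_\Gamma\circ c$, and it is trivial by Theorem~\ref{thm:main}. Now apply Lemma~\ref{lem:sphere}(i).
\end{proof}

\begin{remark}
Taking $k=1$, we see that Watanabe's theta graph diffeomorphism of $D^4$ is isotopic to the identity in $\CP^2$ and in $S^2\times S^2$. We make no claim about elements of $\pi_*B\Diff_\partial(D^4)$ outside the subgroups generated by graph surgeries.
\end{remark}

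\section{Non-smoothable bundles}\label{sec:homeo}

We first recall the result of Lin and Xie that we need. Since $\Homeo_\partial(D^4)$ is contractible, the smooth bundle over $S^2$ classified by $\beta_{K_4}$ extends to a topological $D^4$-bundle over $D^3$, trivialized along the boundary of the fiber. The total space is a $7$-ball. Over the boundary of this ball, the vertical tangent microbundle has the structure of a vector bundle. These data define an element
\[
\sigma\in\pi_7\bigl(B\STop(4),BSO(4)\bigr)\cong\pi_6\bigl(\Top(4)/O(4)\bigr),
\]
which records the formal smooth structure of Watanabe's bundle. Lin and Xie show that the configuration space integral detecting $\beta_{K_4}$ depends only on this structure.

\begin{theorem}[\cite{LX}]\label{thm:LX}
The element $\sigma$ has infinite order.
\end{theorem}

The characteristic number in the next proof is a version of their class $\kappa_\theta$. Our contribution is to realize a nonzero value on a bundle with closed base.

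\begin{theorem}\label{thm:homeo}
Let $X$ be a closed, simply connected, smooth $4$-manifold with $b_2(X)>0$. Then there is a topological $X$-bundle over $S^3$ with no fiberwise smooth structure, and $\pi_2\Diff(X)\otimes\Q\to\pi_2\Homeo(X)\otimes\Q$ is not surjective.
\end{theorem}

\begin{proof}
By~\cite[Theorem~8.7A]{FQ}, the space $\Top(4)/O(4)$ is $2$-connected, with $\pi_3=\Z/2$ and $\pi_4=0$. Hence $(B\STop(4),BSO(4))$ is a rationally $5$-connected pair of simply connected spaces. Moreover, $BSO(4)$ is rationally $3$-connected. By homotopy excision and the rational Hurewicz theorem, the Hurewicz map of the pair is a rational isomorphism in degree $7$. Theorem~\ref{thm:LX} therefore provides a class
\[
\theta\in H^7\bigl(B\STop(4),BSO(4);\Q\bigr)\qquad\text{with}\qquad\langle\theta,\sigma\rangle\ne0.
\]

An element of $\pi_3(B\Homeo(X),B\Diff(X))$ is represented by a topological $X$-bundle $E\to D^3$ which is smooth over $S^2$. Its vertical tangent microbundle is classified by a map $(E,\partial E)\to(B\STop(4),BSO(4))$. Evaluating the pullback of $\theta$ on $[E,\partial E]$ defines a homomorphism
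\[
\kappa\colon\pi_3\bigl(B\Homeo(X),B\Diff(X)\bigr)\to\Q.
\]

Let $\xi$ be obtained by implanting in $X$ the $D^4$-bundle over $D^3$ described above. Outside the implanted ball, this is a smooth product bundle over all of $D^3$. By excision, $\kappa(\xi)=\langle\theta,\sigma\rangle\ne0$.

The boundary of $\xi$ in $\pi_2B\Diff(X)$ is $(\iota_X)_*\beta_{K_4}$, which vanishes by Theorem~\ref{thm:implant}. So $\xi$ is the image of some $\eta\in\pi_3B\Homeo(X)=\pi_2\Homeo(X)$. As $\xi$ has infinite order, no nonzero multiple of $\eta$ comes from $\pi_2\Diff(X)$.

Finally, let $\bar\theta\in H^7(B\STop(4);\Q)$ be the image of $\theta$. On the total space of the bundle over $S^3$ classified by $\eta$, the class $\bar\theta$ evaluates to $\kappa(\xi)\ne0$. Since $\bar\theta$ vanishes on $BSO(4)$, the vertical tangent microbundle admits no vector bundle structure. Thus the bundle has no fiberwise smoothing, for any smooth structure on the fiber.
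\end{proof}

\section{Families of lines in $\CP^2$}\label{sec:lines}

A sphere of self-intersection $1$ in $\CP^2$ can be blown down to give a homotopy $4$-sphere. Melvin~\cite{Melvin} used this to relate Gluck twists to spheres in $\CP^2$, and Hughes, Kim, and Miller~\cite{HKM} showed that many such spheres are isotopic to a line. Here we consider families in which every member is isotopic to a line. The proof below shows that for $k\ge2$, each of Watanabe's bundles occurs as the bundle of exteriors of such a family.

Recall that $\LL$ is the space of oriented smooth spheres isotopic to a complex line, and that $\LL_0\cong\CP^2$ is the space of complex lines.

\begin{theorem}\label{thm:lines}
For $k\ge2$, the cokernel of $\pi_k\LL_0\to\pi_k\LL$ has rank at least $\dim\A_k$. In particular, $\LL$ is not homotopy equivalent to $\LL_0$.
\end{theorem}

\begin{proof}
Fix a line $L$. Let $G\subset\Diff(\CP^2)$ be the union of the components which preserve $\LL$, and let $H\subset G$ be the stabilizer of the oriented sphere $L$. By isotopy extension, there is a fibration $H\to G\to\LL$. It contains the fibration $U(2)\to PU(3)\to\LL_0$.

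Taking normal derivatives maps $H$ to the group of automorphisms of the oriented normal bundle of $L$ which cover orientation-preserving diffeomorphisms of $L$. The homotopy fiber of this map is $\Diff_\partial(D^4)$, where $D^4$ is the exterior of $L$. By Smale's theorem $\Diff^+(S^2)\simeq SO(3)$, and $\operatorname{Map}(S^2,SO(2))\simeq SO(2)$. It follows that $U(2)$ maps to this automorphism group by a weak equivalence. Hence
\[
\pi_{k-1}H\cong\pi_{k-1}\Diff_\partial(D^4)\oplus\pi_{k-1}U(2).
\]

Compose the boundary map of the fibration with the first projection to obtain
\[
\partial\colon\pi_k\LL\to\pi_{k-1}\Diff_\partial(D^4)=\pi_kB\Diff_\partial(D^4).
\]
This vanishes on the image of $\pi_k\LL_0$. By Theorem~\ref{thm:implant}, each element $(\beta_\Gamma,0)\in\pi_{k-1}H$ dies in $\pi_{k-1}G$, so $\beta_\Gamma$ lies in the image of $\partial$. The rank bound follows from Theorem~\ref{thm:watanabe}.

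For the last claim, take $k=2$. Since $\pi_2PU(3)=0$, the group $\pi_2\LL_0\cong\Z$ injects into $\pi_1U(2)$, and hence into $\pi_2\LL$. As $\dim\A_2=1$, the group $\pi_2\LL$ has rank at least $2$.
\end{proof}

\end{document}
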